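\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\q}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{defin}[tm]{Definition}
\newtheorem{pp}[tm]{Proposition}
\newtheorem{rem}[tm]{Remark}

\title[Fermat-type equations: all exponents, almost all coefficients]
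{Fermat-type equations of the form $x^r+y^r=Cz^n$:\\
all exponents and almost all coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a prime $r\geq 11$ and let $C$ run over the positive integers with no prime
factor congruent to $1$ modulo $r$. We prove that, for $100\%$ of these $C$, the
equation $x^r+y^r=Cz^n$ has no solution with $x,y$ coprime and $z\neq0$, for any
exponent $n\geq2$. The same holds for every such $C$ divisible by a certain
integer depending only on $r$.

The proof requires a bound for the exponent that does not grow with $C$, and the
obstacle to such a bound is the trivial solution $(1,-1,0)$. We remove it by
proving a Frey--Mazur statement for a family of Frey curves over the real subfield
of $\Q(\zeta_r)$. For this we apply Chabauty's method at a CM point of the split
and non-split Cartan modular curves.
\end{abstract}

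\maketitle

\section{Introduction}

The modular method, which grew out of the proof of Fermat's Last Theorem, is the
main tool for Diophantine equations with an unknown prime exponent $p$. It has
three stages.
\begin{itemize}
\item[(I)] A solution gives rise to one or more Frey curves $E$ over a totally real
field.
\item[(II)] Modularity and level lowering show that $\bar\rho_{E,p}$ arises from a
Hilbert newform in a finite list.
\item[(III)] Each newform in the list is ruled out.
\end{itemize}
Its principal target is the generalized Fermat equation $Ax^q+By^r=Cz^p$ with
$1/q+1/r+1/p<1$. Darmon and Granville \cite{DG} proved that the number of primitive
solutions is finite when the exponents are fixed, and finiteness is expected to
persist when they vary.

In \cite{F1}, Freitas carried out (I) and (II) for the equations
\begin{equation}\label{main}
x^r+y^r=Cz^p,
\end{equation}
where $r\geq7$ is a fixed prime and no prime factor of $C$ is $\equiv0,1\pmod r$.
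Some of his Frey curves have the remarkable feature that the list in (II) does not
depend on $C$. But that list contains the newform of the curve $E_{(1,-1)}$ attached
to the solution $(1,-1,0)$, which exists for all $C$ and $p$. No condition on $C$
eliminates this newform by a comparison of traces (see \cite[\S3.3]{F1}). His other
Frey curves degenerate at $(1,-1,0)$, at the price of a level divisible by the
primes in $C$.

Much has been done since. Billerey, Chen, Dieulefait and Freitas solved
\eqref{main} for all exponents in particular cases, such as $C=3$ and $r=5,7$
\cite{BCDF1,BCDF2}. For larger $r$ there are results about solutions with $2$ or
$r$ dividing $x+y$; see \cite{FN,BCDF3}. The closest result to ours is the recent
theorem of Freitas \cite{F2}: if $r\geq11$, and $C$ is as above, prime to $3$ and
divisible by certain primes depending on $r$, then \eqref{main} has no non-trivial
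primitive solutions for $p$ large in terms of $r$ and $C$. That proof ends with a
Frey curve whose level contains the primes dividing $C$, so for each $C$ it leaves
open a range of exponents that depends on $C$. In the other direction, Kraus
\cite{Kr} showed that for \emph{fixed} $p$ only finitely many $C$, subject to natural
conditions, admit non-trivial solutions.

\subsection{Summary of results}
We treat all exponents at once.

\begin{defin}
A positive integer is \emph{admissible} if it has no prime factor $\equiv1\pmod r$.
A solution $(a,b,c)\in\Z^3$ of $x^r+y^r=Cz^n$ is \emph{primitive} if $\gcd(a,b)=1$.
\end{defin}

\begin{tm}\label{thmA}
Let $r\geq11$ be a prime and $C_0$ any positive integer. Call an admissible integer
$\gamma$ \emph{exceptional} if, for some $n\geq2$, the equation
\[
x^r+y^r=C_0\gamma z^n
\]
has a primitive solution with $z\neq0$. Then:
\begin{enumerate}
\item the exceptional integers have density zero among the admissible integers;
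\item there is an admissible integer $d$ such that no admissible multiple of $d$ is
exceptional.
\end{enumerate}
\end{tm}

The case $C_0=1$ covers the family of \cite{F1}. No lower bound on $n$ and no
condition on the solution at $2$ or $r$ is imposed. Write
$\phi_r(x,y)=(x^r+y^r)/(x+y)$. Theorem~\ref{thmA} follows from a finiteness
statement in which $\gamma$ no longer appears.

\begin{tm}\label{thmB}
Let $r\geq11$ be a prime and $S$ a finite set of primes. There are finitely many
sets $\cP_1,\dots,\cP_t$ of primes $\equiv-1\pmod r$, each of positive lower
density, with the following property. If $d\geq1$ has a prime factor in every
$\cP_i$, then there are only finitely many coprime pairs $(a,b)$ such that
$d\mid a+b$ and
\[
\phi_r(a,b)=Dc^n
\]
for some integers $c$, $n\geq2$ and $D$, with all prime factors of $D$ in $S$.
\end{tm}

The main point is the elimination of $E_{(1,-1)}$. We use the Frey curves
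$E^\bk_{(a,b)}$ defined in \eqref{frey}, which have $j$-invariant $1728$ at
$(1,-1)$. The next theorem is of the kind predicted by the Frey--Mazur conjecture.
It does not assume that $(a,b)$ solves any equation.

\begin{tm}\label{thmC}
Let $r\geq11$ be a prime. There is a constant $B_r$ with the following property. Let
$p>B_r$ be a prime and $a,b$ coprime integers. Suppose that, for every $\bk$, the
Galois module $E^\bk_{(a,b)}[p]$ is isomorphic to the $p$-torsion of a quadratic
twist (possibly trivial) of $E^\bk_{(1,-1)}$. Then $a+b=0$.
\end{tm}

The hypothesis gives a point on the modular curve $X$ attached to the normalizer of
a Cartan subgroup modulo $p$. Darmon--Merel \cite{DM} and Ellenberg \cite{El} treat
such points by Mazur's formal immersion at a cusp \cite{Maz}, and
Dieulefait--Freitas \cite{DF} apply Ellenberg's work when $r=5$. Over a field of
larger degree, Kamienny's version of this method \cite{Kam} needs a prime at which
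all conjugates of the point reduce to cusps. Our curves have no such prime. We
replace the cusp by the CM point $P_0\in X(\Q)$ above $j=1728$, and argue as follows.
\begin{itemize}
\item[(a)] At a prime $q=m_0^2+m^2$ with $m$ small, two of the Frey curves are
confined to very small isogeny classes. For most such $q<p/2$ this forces
$q\mid a+b$, and then all the conjugates reduce to $P_0$.
\item[(b)] A first moment of twisted central $L$-values gives a differential on $X$
that does not vanish at $P_0$ and, by Kato's theorem, annihilates an eigenspace of
the Mordell--Weil group.
\item[(c)] Modular symbols allow us to choose this differential so that its value at
$P_0$ has height $O(\log p)$. Chabauty's method shows that the value is divisible by
almost all the primes found in (a), and there are too many of them.
\end{itemize}
Averages of $L$-values were used to find rank zero quotients in \cite{El}, and
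averages weighted by CM periods are studied in \cite{MR}. Formal immersions away
from the cusps, in characteristic $p$, appear in \cite{Pa}.

\begin{rem}
The integer $d$ is not explicit, and the theorems do not decide a prescribed
coefficient such as $C=1$. The primes $r=5,7$ are not covered, because
Lemma~$\ref{two}$ needs $r\geq11$.
\end{rem}

\subsection*{Notation}
Fix a prime $r\geq11$ and view $\Qb$ inside $\C$. Put $\zeta=e^{2\pi i/r}$,
$K=\Q(\zeta+\zeta^{-1})$ and $I=(\Z/r\Z)^\times/\{\pm1\}=\Gal(K/\Q)$. Fix a faithful
character $\chi$ of the cyclic group $I$. It is an even, non-real Dirichlet character
of conductor $r$. We write $h$ for the absolute logarithmic height. Implied constants
may depend on $r$ and $\epsilon$, but never on $p$, $a$ or $b$.

\subsection*{Organization}
Section~\ref{curves} contains stages (I) and (II). In Section~\ref{elim} we deduce
Theorems~\ref{thmA} and~\ref{thmB} from Theorem~\ref{thmC}. Sections~\ref{force},
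\ref{cartan} and~\ref{small} provide the primes in (a), the non-vanishing in (b) and
the height bound in (c). Theorem~\ref{thmC} is proved in Section~\ref{last}.

\section{The Frey curves}\label{curves}

\subsection{The factors of $\phi_r(x,y)$}
For $k\in I$ put
\[
\omega_k=\zeta^k+\zeta^{-k},\qquad f_k=x^2+\omega_kxy+y^2,\qquad
\kappa_k=\frac{2+\omega_k}{2-\omega_k}=\cot^2\frac{\pi k}{r},
\]
so that $\phi_r=\prod_{k\in I}f_k$. The numbers $2-\omega_k$ and
$\omega_k-\omega_{k'}$, for $k\neq k'$, are units outside $r$ and have valuation $1$
at the prime of $K$ above $r$. In particular $\kappa_k-\kappa_{k'}$ is a unit outside
$2r$. If $a,b$ are coprime, then $a+b$ and the $f_k(a,b)$ are pairwise coprime outside
$r$, and every prime factor of $\phi_r(a,b)$ other than $r$ is $\equiv1\pmod r$
\cite[\S2.1]{F1}.

\begin{lemma}\label{kappa}
We have $\sum_{k\in I}\psi(k)\kappa_k\neq0$ for every character $\psi$ of $I$. Hence
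the $\kappa_k$ are linearly independent over $\Q$.
\end{lemma}
\begin{proof}
For $\psi=1$ the sum is positive. Otherwise it equals $r^2\pi^{-2}L(2,\psi)$, because
$1+\kappa_k=r^2\pi^{-2}\sum_{n\in k+r\Z}n^{-2}$. The $\kappa_k$ are the conjugates of
$\kappa_1$, so they form a normal basis of $K$.
\end{proof}

\subsection{The curves $E^\bk_{(a,b)}$}
Let $\bk=(k_1,k_2)$ be a pair of distinct elements of $I$. For coprime $a,b$ put
\[
A=\frac{2-\omega_{k_2}}{\omega_{k_1}-\omega_{k_2}}f_{k_1}(a,b),\qquad
B=\frac{2-\omega_{k_1}}{\omega_{k_2}-\omega_{k_1}}f_{k_2}(a,b).
\]
Both fractions are units, $AB\neq0$, and $A+B=(a+b)^2$. Define
\begin{equation}\label{frey}
E^\bk_{(a,b)}:\quad Y^2=X^3+2(a+b)X^2+AX .
\end{equation}
These are the curves of \cite[\S5]{F1}, where they are considered for
$r\equiv1\pmod4$ and special $\bk$. We have $\Delta=2^6A^2B$ and $c_4=2^4(A+4B)$. So
at a prime $\q\nmid2r$ the model is minimal, and the reduction is multiplicative if
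$\q\mid AB$ and good otherwise.

The curve with its point $(0,0)$ defines the point $u=-A/B$ of
$Y_0(2)=\mathbb G_m$ over $\Z[1/2]$. Its $j$-invariant is $J(u)$, and that of its
quotient by $(0,0)$ is $J(1/u)$, where
\begin{equation}\label{J}
J(u)=\frac{64(4-u)^3}{u^2}=1728-\frac{64(u-1)(u+8)^2}{u^2}.
\end{equation}
From $4f_k(a,b)=(2+\omega_k)(a+b)^2+(2-\omega_k)(a-b)^2$ we get
\begin{equation}\label{u}
u=u_\bk(s):=\frac{1+\kappa_{k_1}s}{1+\kappa_{k_2}s},\qquad\text{where}\quad
s=\Big(\frac{a+b}{a-b}\Big)^2\in\PP^1(\Q).
\end{equation}
The M\"obius transformation $u_\bk$ is invertible modulo every prime not dividing
$2r$. Finally, we write $E_0^\bk$ for $E^\bk_{(1,-1)}$, that is,
\begin{equation}\label{E0}
E^\bk_0:\quad Y^2=X^3+D_\bk X,\qquad
D_\bk=\frac{(2-\omega_{k_1})(2-\omega_{k_2})}{\omega_{k_1}-\omega_{k_2}}.
\end{equation}
This curve has CM by $\Z[i]$ and good reduction outside $2r$.

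\subsection{Irreducibility and level lowering}
Let $S$ be a finite set of primes containing $2$ and $r$. A coprime pair $(a,b)$ is
an \emph{$(S,p)$-pair} if $p\mid\upsilon_q(\phi_r(a,b))$ for all primes $q\notin S$.

\begin{pp}\label{LL}
There are a constant $M_S$ and a finite set $\mathcal F$ of Hilbert newforms over
$K$, of parallel weight $2$, trivial character and level supported above $S$, with
the following property. If $p>M_S$ is prime, $(a,b)$ is an $(S,p)$-pair and
$E=E^\bk_{(a,b)}$, then $\bar\rho_{E,p}$ is absolutely irreducible and
$\bar\rho_{E,p}\sim\bar\rho_{\ff,\mathfrak P}$ for some $\ff\in\mathcal F$ and some
$\mathfrak P\mid p$.
\end{pp}
\begin{proof}
Every elliptic curve over an abelian totally real field unramified at $3,5,7$ is
modular \cite{Yo}; for our curves see also \cite[\S6]{F1}. Take $p\notin S$, so that
$E$ is semistable above $p$. By \cite[Theorem~2]{FS1} this implies that
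$\bar\rho_{E,p}$ is irreducible once $p$ exceeds a constant depending only on $K$.
Being odd, it is absolutely irreducible. At every prime $\q$ not above $S$ the curve
is semistable and $p\mid\upsilon_\q(\Delta)$. Level lowering, in the form of
\cite[Theorem~7]{FS2}, gives a newform whose level divides the part of the conductor
of $E$ above $S$. Conductor exponents of elliptic curves over $K$ are bounded, so
only finitely many levels occur.
\end{proof}

\section{Eliminating newforms}\label{elim}

In this section we take Theorem~\ref{thmC} for granted. The newforms unrelated to
$E^\bk_0$ are removed by primes dividing $a+b$. We follow \cite[\S3]{F2}, working with
adjoint representations because our traces are determined only up to sign.

Call $(\ff,\bk)$, with $\ff\in\mathcal F$, \emph{removable} if $\ff$ is not the
newform of a quadratic twist of $E^\bk_0$. In that case let $\cP(\ff,\bk)$ be the set
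of primes $\ell\notin S$ such that $\ell\equiv-1\pmod r$ and
$a_\fl(\ff)^2\neq a_\fl(E^\bk_0)^2$ for some $\fl\mid\ell$ in $K$.

\begin{lemma}\label{cheb}
The set $\cP(\ff,\bk)$ has positive lower density.
\end{lemma}
\begin{proof}
Let $U$ and $V$ be the three-dimensional adjoint representations over $\Qb_2$
attached to $\ff$ and $E^\bk_0$. They are semisimple, with Frobenius traces
$a_\fl^2/\Norm(\fl)-1$. Let $\varepsilon$ be the character of $\Q(\zeta)/K$. Suppose
that the traces of $U$ and $V$ agree wherever $\varepsilon=-1$. Then
\[
U\oplus(V\otimes\varepsilon)\cong V\oplus(U\otimes\varepsilon).
\]
Now $V$ is the sum of the character of $K(i)/K$ and of $\Ind_{K(i)}^K\psi$, where
$\psi$ has infinite order and conjugate $\psi^{-1}$. Since $K(i)\neq\Q(\zeta)$,
neither summand is isomorphic to its twist by $\varepsilon$. So both occur in $U$,
and $U\cong V$. Two-dimensional representations with isomorphic adjoints are twists
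of each other, and here the twist is quadratic because the determinants agree. This
contradicts the hypothesis.

The traces therefore differ on a non-empty open subset of $\{\varepsilon=-1\}$. We
conclude by Chebotarev's theorem, since the degree one primes of $K$ that are inert
in $\Q(\zeta)$ are those above primes $\ell\equiv-1\pmod r$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thmB}$]
We may assume $2,r\in S$. Take for the $\cP_i$ the sets $\cP(\ff,\bk)$. Let $d$ be as
in the statement. It suffices to show that there are only finitely many $(a,b)$ with
$d\mid a+b$ which are $(S,p)$-pairs for some prime $p$.

Suppose first that $p>\max(M_S,B_r,d)$. Fix $\bk$, and let $\ff$ be given by
Proposition~\ref{LL}. If $(\ff,\bk)$ is removable, choose $\ell\mid d$ in
$\cP(\ff,\bk)$ and a corresponding $\fl$. As $\ell\mid a+b$, the curve
$E^\bk_{(a,b)}$ reduces modulo $\fl$ to $Y^2=X^3+a^2D_\bk X$, a quadratic twist of the
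reduction of $E^\bk_0$. Hence $p$ divides the norm of the non-zero number
$a_\fl(\ff)^2-a_\fl(E^\bk_0)^2$. This bounds $p$ in terms of $r$, $S$ and $d$. For
larger $p$, no $\bk$ leads to a removable pair, and Theorem~\ref{thmC} gives
$(a,b)=\pm(1,-1)$.

Finitely many $p$ remain. For each of them, an $(S,p)$-pair solves one of finitely
many equations $z^p=D^{p-1}\phi_r(x,y)$. Since $\phi_r$ has more than four simple
roots, each has finitely many solutions with $x,y$ coprime \cite[Theorem~1]{DG}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thmA}$]
Apply Theorem~\ref{thmB} to the set $S$ of prime factors of $2rC_0$. Let $d$ be a
product of distinct primes $\equiv-1\pmod r$ with a factor in every $\cP_i$. Suppose
that $(a,b,c)$ is a primitive solution with $c\neq0$ for an admissible multiple
$\gamma$ of $d$. Then $d\mid a+b$, because $d$ is prime to $\phi_r(a,b)$. A prime
$q\notin S$ dividing $\phi_r(a,b)$ does not divide $C_0\gamma(a+b)$, so
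$n\mid\upsilon_q(\phi_r(a,b))$. Thus $(a,b)$ lies in a finite set independent of
$\gamma$ and $n$. Since $\gamma$ divides $a^r+b^r\neq0$, \emph{only finitely many
multiples of $d$ are exceptional}. Multiplying $d$ by a large prime
$\equiv-1\pmod r$ proves (2).

By Landau's theorem, the number of admissible integers up to $x$ is asymptotic to a
positive multiple of $x(\log x)^{-1/(r-1)}$. So the multiples of an admissible $m$
have relative density $1/m$. Those admissible integers with no factor in a finite set
$\mathcal Q_i\subset\cP_i$ then have relative density
$\prod_{\ell\in\mathcal Q_i}(1-1/\ell)$, which is as small as we please for suitable
$\mathcal Q_i$. An admissible integer with a factor in every $\mathcal Q_i$ is a
multiple of one of finitely many $d$ as above, so only finitely many of these are
exceptional. This proves (1).
\end{proof}

\section{Forcing primes to divide $a+b$}\label{force}

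The aim of this section is the following result.

\begin{pp}\label{many}
Let $p$ be large in terms of $r$, and let $(a,b)$ satisfy the hypothesis of
Theorem~$\ref{thmC}$. Then $a+b$ is divisible by at least $p^{0.7}$ primes $q\leq p/2$
with $q\equiv1\pmod{4r}$.
\end{pp}

\subsection{Simultaneous complex multiplication}
For $m\geq1$, let $\cU_m$ be the set of $u\in\Qb^\times$ such that $J(u)$ and $J(1/u)$
are both invariants of curves with CM by an order containing $\Z[mi]$. It is Galois
stable. Such a curve is the image of $\C/\Z[i]$ under a cyclic isogeny of degree
dividing $m$, and such an isogeny changes the height of $j$ by $O(\log2m)$. Therefore
\begin{equation}\label{Um}
\#\cU_m\ll m^{1+\epsilon},\qquad h(u)\ll\log2m\quad\text{for }u\in\cU_m.
\end{equation}
We say that $\bk$ and $\bk'$ are \emph{independent} if they differ as unordered
pairs.

\begin{lemma}\label{andre}
There is an odd multiple $M$ of $r$ with the following property. Let
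$m\equiv2\pmod4$ be prime to $M$, let $\bk,\bk'$ be independent, and let
$s\in\PP^1(\Qb)$. If $u_\bk(s)$ and $u_{\bk'}(s)$ lie in $\cU_m$, then $s=0$.
\end{lemma}
\begin{proof}
By Andr\'e's theorem \cite{An}, an irreducible plane curve with non-constant
coordinates that contains infinitely many pairs of singular moduli is a modular curve
$\Phi_n=0$. On such a curve the two coordinates have the same poles. The poles of
$J\circ u_\bk$ are $-1/\kappa_{k_1}$ and $-1/\kappa_{k_2}$, so the image of
$(J\circ u_\bk,J\circ u_{\bk'})$ is not modular. Hence only finitely many $s$ have
$u_\bk(s),u_{\bk'}(s)\in\bigcup_m\cU_m$ for some independent $\bk,\bk'$. Let $M$ be
$r$ times the product of the odd primes dividing the conductors of the CM orders that
arise in this way.

Now let $m$ and $s$ be as in the statement, and let $u$ be $u_\bk(s)$ or
$u_{\bk'}(s)$. The conductors attached to $J(u)$ and $J(1/u)$ divide $m$, so they
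divide $2$. They are not both $2$, because $\Z[2i]$ has class number one and no
element of norm $2$. So $J(u)$ or $J(1/u)$ is $1728$, and $u\in\{1,-8,-1/8\}$ by
\eqref{J}. If $s\neq0$ then $u\neq1$. After reordering $\bk$ and $\bk'$ we get
$u_\bk(s)=u_{\bk'}(s)=-8$, that is,
$\kappa_{k_1}+8\kappa_{k_2}=-9/s=\kappa_{k'_1}+8\kappa_{k'_2}$. This contradicts
Lemma~\ref{kappa}.
\end{proof}

\subsection{Primes with small isogeny classes}

\begin{lemma}\label{two}
Let $q\equiv1\pmod{4r}$ be a prime, write $q=m_0^2+m^2$ with $m$ even, and let
$\q\mid q$ in $K$. There are independent $\bk,\bk'$ such that $a_\q(E^\bk_0)$ and
$a_\q(E^{\bk'}_0)$ lie in $\{\pm2m_0\}$.
\end{lemma}
\begin{proof}
Reduce modulo a prime of $\Q(\zeta)$ above $\q$, and put
$[v]=\zeta^v-\zeta^{-v}\in\F_q^\times$. Since $-1$ is a square in $\F_q$, the
quadratic character of $[v]$ depends only on $v\in I$, and $2-\omega_{2v}=-[v]^2$ is a
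square. As $\#I\geq5$, there are at least two subsets $\{v,v'\}\subset I$ of size two
for which $[v][v']$ is a square. They give independent pairs $\bk=(v+v',v-v')$. For
these, $\omega_{k_1}-\omega_{k_2}=[v][v']$, so $-D_\bk$ is a square by \eqref{E0}. The
reduction of $E^\bk_0$ then has full $2$-torsion over $\F_q$. Its Frobenius is an
element of $1+2\Z[i]$ of norm $q$, hence equal to $\pm m_0\pm mi$.
\end{proof}

We need Gaussian primes close to the real axis. The following consequence of a
theorem of Maknys \cite{Mak} is contained in the version stated by James and Pollack
\cite{JP}, who use it to count extremal primes of CM curves.

\begin{tm}[Maknys]\label{maknys}
Fix an invertible residue class of $\Z[i]$ to a non-zero modulus. For large $x$, it
contains $\gg x^{0.749}/(\log x)^2$ elements $\varpi$ of prime norm with
$x<|\varpi|^2\leq2x$ and $0<\arg\varpi<2x^{-0.251}$.
\end{tm}

\begin{proof}[Proof of Proposition~$\ref{many}$]
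Apply Theorem~\ref{maknys} with $x=p/4$ to the class $\varpi\equiv1+2i\pmod4$,
$\varpi\equiv i\pmod M$. Writing $\varpi=m_0+mi$, we get a set $\mathcal Q$ of
$\gg p^{0.749}/(\log p)^2$ primes $q=m_0^2+m^2\leq p/2$ with
\[
q\equiv1\ (\mathrm{mod}\ 4r),\qquad m\equiv2\ (\mathrm{mod}\ 4),\qquad\gcd(m,M)=1,
\qquad0<m\leq3p^{0.249}.
\]
Let $q\in\mathcal Q$, let $\fQ$ be a prime of $\Qb$ above $q$, and let $\q$ be the
prime of $K$ below it. Take $\bk,\bk'$ from Lemma~\ref{two}.

Put $E=E^\bk_{(a,b)}$, and let $E'$ be a quadratic twist of $E^\bk_0$ with
$E[p]\cong E'[p]$. Inertia at $\q$ acts unipotently on $E[p]$ and through $\pm1$ on
$E'[p]$. So it acts trivially, and $E'$ has good reduction at $\q$. If $E$ had
multiplicative reduction, we would have $a_\q(E')\equiv\pm(q+1)\pmod p$. Hasse's bound
excludes this, since $(\sqrt q+1)^2<p$. So $E$ has good reduction, and
$a_\q(E)=a_\q(E')=\pm2m_0$ because $4\sqrt q<p$.

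The reduction of $E$ and its quotient by $(0,0)$ are thus ordinary, and their
Frobenius generates $\Z[mi]$. Take the canonical lift of this $2$-isogeny, which
preserves both endomorphism rings. It shows that $u_\bk(s)$ is congruent modulo $\fQ$
to an element of $\cU_m$. The same holds for $\bk'$. Hence
\[
s\equiv s_1\equiv s_2\pmod\fQ\qquad\text{for some }s_1\in u_\bk^{-1}(\cU_m),\quad
s_2\in u_{\bk'}^{-1}(\cU_m).
\]
If $s_1=s_2$, then $s_1=0$ by Lemma~\ref{andre}, so $q\mid a+b$.

We count the $q$ for which $s_1\neq s_2$. By Liouville's inequality, two distinct
points $s_1,s_2\in\PP^1(L)$, where $L=K(s_1,s_2)$, are congruent modulo
\[
\ll[L:\Q]\,(h(s_1)+h(s_2)+1)
\]
primes of $L$. Pairs that are conjugate over $K$ give the same rational primes, and
$[L:K]$ is the size of the orbit. By \eqref{Um}, a given $m$ therefore accounts for
$\ll(\#\cU_m)^2\log2m\ll m^{2+\epsilon}$ primes $q$. The sum over $m\leq3p^{0.249}$ is
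$O(p^{0.748})$. All the other primes in $\mathcal Q$ divide $a+b$.
\end{proof}

\section{Non-vanishing at a CM point}\label{cartan}

\subsection{The Cartan modular curve}
From now on $p$ is a large prime. Let $G=\PGL_2(\F_p)$, and let $N$ be the centralizer
in $G$ of $\iota=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. It is
the normalizer of a Cartan subgroup, split if $p\equiv1\pmod4$ and non-split
otherwise, and $[G:N]\geq p(p-1)/2$.

Let $\widetilde X$ be the compactified coarse moduli curve of elliptic curves with a
basis of $E[p]$ up to scalars. Put $X=\widetilde X/N$. Both curves are smooth over
$\Z[1/p]$. The curve $X$ classifies pairs $(E,\cA)$, where $\cA\subset\End(E[p])$ is a
subalgebra isomorphic to $\Z[i]/p$. It has the rational point
\[
P_0=(Y^2=X^3+X,\ \Z[i]/p).
\]
All automorphisms of this elliptic curve preserve $\cA$, so $j\colon X\to\PP^1$ is
\'etale along $P_0$ over $\Z[1/6p]$. Thus $w=j-1728$ is a formal parameter there. We
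expand a differential on $X$ as
\[
\omega=\sum_{n\geq0}c_n(\omega)w^n\,dw.
\]

For $p\nmid n$, let $\Delta_n$ be the set of integer matrices of determinant $n$ whose
image in $G$ lies in $N$, and put $\Gamma=\Delta_1$. Then $X(\C)$ is the
compactification of $\Gamma\backslash\HH$, the point $P_0$ is the image of $i$, and the
Hecke operator $T_n$ is the sum over the $\sigma(n)$ cosets in
$\Gamma\backslash\Delta_n$.

We recall some standard facts. The quotient of $\widetilde X$ by the diagonal torus is
$X_0(p^2)$. The space of regular differentials on $\widetilde X_\C$ is the sum of its
Hecke eigenspaces $\Omega_f$, where $f=\sum a_f(n)e^{2\pi in\tau}$ runs over the
newforms of weight $2$, trivial character and level $p$ or $p^2$. As a representation
of $G$, the space $\Omega_f$ consists of the vectors in the local component of $f$ at
$p$ that are fixed by $1+pM_2(\Z_p)$. It is \emph{irreducible}, since no twist of $f$
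has level one, and it is the Steinberg representation if $f$ has level $p$. The
differentials on $X$ are $\bigoplus_f\Omega_f^N$.

If $f$ has level $p^2$ and $\Omega^N_f\neq0$, then $f$ has Atkin--Lehner eigenvalue
$+1$. In the split case this holds because $X=X_0^+(p^2)$. In the non-split case it
follows from Chen's isogeny between the Jacobian of $X$ and the new part of the
Jacobian of $X_0^+(p^2)$ \cite{Ch}.

\begin{tm}\label{nonvan}
For all large $p$ there are a newform $f$ and $\omega\in\Omega_f^N$ such that
$L(f\otimes\chi,1)\neq0$ and $c_0(\omega)\neq0$.
\end{tm}

\subsection{A weighted trace formula}
Put $\theta(n)=\sum(\alpha/|\alpha|)^4$, the sum being over the $\alpha\in\Z[i]$ of
norm $n$.

\begin{pp}\label{trace}
There are weights $W_f\geq0$ such that:
\begin{enumerate}
\item if $W_f\neq0$, then $c_0$ is not identically zero on $\Omega_f^N$;
\item $\sum_fW_f\,a_f(n)=\theta(n)+O(np^{-2+\epsilon})$ for all $n\leq p^2$ prime to
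$p$;
\item the sum of $W_f$ over the newforms of level $p$ is $O(1/p)$.
\end{enumerate}
\end{pp}
\begin{proof}
We would like to sum a Poincar\'e series of weight $2$. It does not converge
absolutely, so we truncate it and use the spectral gap.

\emph{The kernel.} Identify $\HH$ with the unit disc by $z=(\tau-i)/(\tau+i)$. A real
matrix $\delta$ of determinant $n>0$ acts by
$z\mapsto(\alpha z+\beta)/(\bar\beta z+\bar\alpha)$, where
\[
2\alpha=\delta_{11}+\delta_{22}+i(\delta_{12}-\delta_{21}),\qquad
2\beta=\delta_{11}-\delta_{22}-i(\delta_{12}+\delta_{21}),
\]
and $|\alpha|^2-|\beta|^2=n$. An integer matrix of determinant $n$ lies in $\Delta_n$
if and only if $p$ divides $2\alpha$ or $2\beta$ in $\Z[i]$.

For a holomorphic differential on the disc put $\Lambda(F(z)\,dz)=F'(0)$. Since $w$
has a double zero at $z=0$, on differentials coming from $X$ the functional $\Lambda$
is a non-zero multiple of $c_0$. For $g\in\SL_2(\mathbb R)$ put
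$\tilde\omega(g)=\Lambda(g^*\omega)$. For $\omega=z\,dz$ this function is
\[
\mu(g)=(1-2|\beta|^2)/\bar\alpha^4,\qquad|\mu(g)|\leq2|\alpha|^{-2}.
\]
It is the diagonal matrix coefficient of a unit vector of weight $4$ in the discrete
series representation $\mathcal D$ of lowest weight $2$. Let $\mathcal H$ be the
weight $4$ subspace of $L^2(\Gamma\backslash\SL_2(\mathbb R))$. Its
$\mathcal D$-isotypic part consists of the $\tilde\omega$, with $\omega$ a regular
differential on $X$.

Let $\mu_Y$ be the product of $\mu$ and the indicator function of
$\{|\alpha|^2\leq Y\}$. This set has Haar measure proportional to $Y-1$. On the part
of $\mathcal H$ belonging to an irreducible representation $\pi$, right convolution
by $\mu_Y$ is the scalar
\[
\lambda_Y(\pi)=\int\mu_\pi\,\overline{\mu_Y},
\]
where $\mu_\pi$ is the diagonal matrix coefficient of a unit vector of weight $4$.
Since $\Gamma\supset\Gamma(p)$, Selberg's $3/16$ theorem \cite{Se} and \cite{CHH} give
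$|\mu_\pi|\leq\Xi^{1/2}\ll|\alpha|^{-2/5}$ uniformly, where $\Xi$ is the
Harish-Chandra function. So $\int\mu_\pi\bar\mu$ converges absolutely. It vanishes for
$\pi\not\cong\mathcal D$, because $\mu_\pi$ and $\mu$ are then eigenfunctions, with
different characters, of the convolution algebra of compactly supported functions of
weight $4$ on both sides. Estimating the tails, we find
\begin{equation}\label{gap}
\lambda_Y(\mathcal D)=\|\mu\|^2+O(Y^{-1}),\qquad
\lambda_Y(\pi)=O(Y^{-1/5})\quad\text{for }\pi\not\cong\mathcal D.
\end{equation}

\emph{The weights.} Fix $\nu=\mu_{Y_0}$ with $Y_0>1$. Its support lies over a disc
centred at $i$. We take $Y_0$ so close to $1$ that the $\SL_2(\Z)$-translates of this
disc are equal or disjoint. Put $\lambda_0=\lambda_{Y_0}(\mathcal D)>0$ and
\[
\Phi(g)=\sum_{\gamma\in\Gamma}\nu(\gamma g).
\]
Then $\Phi\in\mathcal H$ and $\|\Phi\|\ll1$. Let $\Phi_f$ be the projection of $\Phi$
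on $\{\tilde\omega:\omega\in\Omega_f^N\}$, and define
$W_f=\lambda_0^{-2}\|\mu\|^2\|\Phi_f\|^2$. Unfolding gives
$\langle\tilde\omega,\Phi\rangle=\lambda_0\Lambda(\omega)$, which proves (1).

\emph{Proof of} (2). Take $Y=p^{30}$ and $\eta=\lambda_0^{-2}\,\nu*\mu_Y*\nu$. We
compute $\lambda_0^{-2}\langle T_n(\Phi*\mu_Y),\Phi\rangle$ in two ways: spectrally,
using \eqref{gap} and $\|T_n\|\leq\sigma(n)$, and by unfolding. This gives
\[
\sum_fW_f\,a_f(n)+O(\sigma(n)p^{-6})=\sum_{\delta\in\Delta_n}\eta(\delta/\sqrt n).
\]
We have $\nu*\mu=\mu*\nu=\lambda_0\mu$, so $\eta=\mu$ on the rotations. Also
$\eta\ll|\alpha|^{-2}$, and $\eta$ is supported on $|\alpha|^2\ll Y$.

The $\delta$ with $\beta=0$ correspond to the $\alpha\in\Z[i]$ of norm $n$, and they
contribute $\theta(n)$. For any other $\delta$, one of $2\alpha,2\beta$ equals $p\xi$
with $0\neq\xi\in\Z[i]$, and $|\alpha|\geq p|\xi|/2$. Given $\xi$, the norm of the
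other one is determined and is $p^{O(1)}$, so there are $O(p^\epsilon)$ choices for
it. These $\delta$ contribute
\[
\ll p^\epsilon\sum_{0<|\xi|\ll p^{15}}\frac n{p^2|\xi|^2}\ll np^{-2+2\epsilon}.
\]

\emph{Proof of} (3). Pull $\Phi$ back along $\widetilde X\to X$. The points above
$P_0$ have their $G$-stabilizers inside $N$. So the $[G:N]$ translates of $\Phi$ have
disjoint supports, and form an orthogonal basis of a copy of $\Ind_N^G1$. The
projection of $\Phi$ on a subrepresentation of dimension $m$ therefore has squared norm
$m\|\Phi\|^2/[G:N]$. Since $N$ has at most two orbits on $\PP^1(\F_p)$, the Steinberg
part of $\Ind_N^G1$ has dimension at most $p$. This gives (3).
\end{proof}

\subsection{Proof of Theorem~\ref{nonvan}}
For $\psi\in\{\chi,\bar\chi\}$ put
\[
S_f(\psi)=\sum_{p\nmid n}\frac{a_f(n)\psi(n)}n\,e^{-2\pi n/(pr)}\ll p^{1/2+\epsilon}.
\]
Let $f$ have level $p^2$ and $W_f\neq0$. Then $f\otimes\chi$ has conductor $p^2r^2$,
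and its functional equation gives
\begin{equation}\label{afe}
L(f\otimes\chi,1)=S_f(\chi)+\varepsilon_pS_f(\bar\chi),\qquad|\varepsilon_p|=1.
\end{equation}
The root number $\varepsilon_p$ is the same for all these $f$, since they have the
same level and the same Atkin--Lehner eigenvalue.

The series $L_\psi(s)=\sum\theta(n)\psi(n)n^{-s}$ is four times the $L$-function of a
unitary Hecke character of $\Q(i)$ with non-trivial infinity type. So it is entire and
$L_\psi(1)\neq0$. Fix a prime $\ell\equiv3\pmod4$ with $\chi(\ell)\notin\mathbb R$. We
have $a_f(\ell)a_f(n)=a_f(\ell n)+\ell a_f(n/\ell)$ and $\theta(\ell n)=\theta(n/\ell)$,
where terms with non-integral argument are zero. Hence, as $p\to\infty$,
Proposition~\ref{trace}(2) gives
\begin{align*}
\sum_fW_fS_f(\psi)&=L_\psi(1)+o(1),\\
\sum_fW_f\,a_f(\ell)S_f(\psi)&=(1+1/\ell)\,\psi(\ell)L_\psi(1)+o(1).
\end{align*}
Indeed, the terms with $n>p^{3/2}$ are negligible. The error terms, and the omitted
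main terms with $p\mid n$, add up to $O(p^{-1+\epsilon})$. The smoothed main sums tend
to the stated values by Mellin inversion. By Proposition~\ref{trace}(3), the newforms
of level $p$ contribute $O(p^{-1/2+\epsilon})$ and can be dropped.

Suppose that, for infinitely many $p$, the value \eqref{afe} vanishes for all $f$ of
level $p^2$ with $W_f\neq0$. Along these $p$,
\[
L_\chi(1)+\varepsilon_pL_{\bar\chi}(1)=o(1),\qquad
\chi(\ell)L_\chi(1)+\varepsilon_p\bar\chi(\ell)L_{\bar\chi}(1)=o(1).
\]
Then $(\chi(\ell)-\bar\chi(\ell))L_\chi(1)=0$, which is false. We conclude by
Proposition~\ref{trace}(1).\qed

\section{A differential of small height}\label{small}

Let $\mathcal V$ be the sum of the $\Omega_f$ with $L(f\otimes\chi,1)\neq0$. We need an
arithmetic form of Theorem~\ref{nonvan}.

\begin{pp}\label{omega}
For all large $p$ there is a regular differential $\omega$ on $X$ over $\Z[\chi,1/p]$
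such that $\omega\in\mathcal V^N$ and $3\cdot1728^2p^5c_0(\omega)$ is a non-zero element
of $\Z[\chi]$ whose norm has absolute value at most $p^{O(1)}$.
\end{pp}

The following lemma controls the denominators at $p$.

\begin{lemma}\label{denom}
Let $F$ be a cusp form of weight $2$ on $\Gamma(p)$ with Fourier coefficients in $\Z$.
For every $\gamma\in\SL_2(\Z)$, the Fourier coefficients of $p^3F|\gamma$ are algebraic
integers.
\end{lemma}
\begin{proof}
Away from $p$ this is the $q$-expansion principle. At $p$, add a full level $3$
structure, and take a connected component of the regular Katz--Mazur model of level
$\Gamma(p)$ over $W(\overline{\F}_p)[\zeta_p]$. Its special fibre is reduced. It has
$p+1$ components $Z_v$, which are permuted transitively by $\SL_2(\F_p)$ and pass
through all the supersingular points \cite[\S\S13.7--13.8]{KM}. Let $n_0$ be the number
of these points. The Hasse invariant shows that the Hodge bundle has degree
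$n_0/(p-1)$ on the curve of level $3$. So it has degree $p(p+1)n_0$ on the special
fibre, and degree $pn_0$ on each $Z_v$.

View $F$ as a rational section of the square of the Hodge bundle. Let $m_v$ be its
order along $Z_v$, and choose $v$ with $m_v$ minimal. The horizontal part of the divisor
of $F$ is effective, so intersecting this divisor with $Z_v$ gives
\[
2pn_0\geq\sum_{v'\neq v}(m_{v'}-m_v)\,Z_{v'}\cdot Z_v\geq n_0\sum_{v'}(m_{v'}-m_v).
\]
The order along the component through $\infty$ is non-negative. Hence
$m_v\geq-2p\geq-3(p-1)$. Since $p$ has order $p-1$ along every component, $p^3F$ is
regular on the whole model.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{omega}$]
\emph{Forms with small coefficients.} Consider the twisted winding element
\[
\mathbf e=\sum_{v=1}^{r-1}\bar\chi(v)\{\infty,v/r\}\in H_1(X_0(p^2),\Z[\chi]).
\]
It is a closed cycle because the cusps $v/r$ are all equivalent. By Birch's formula,
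its $f$-isotypic component is non-zero if and only if $L(f\otimes\chi,1)\neq0$. Here we
use that $L(f\otimes\bar\chi,1)$ is the complex conjugate of $L(f\otimes\chi,1)$.

For a homomorphism $\varphi\colon H_1(X_0(p^2),\text{cusps};\Z)\to\Z$ put
\[
F_\varphi(\tau)=\sum_{n\geq1}\varphi(T_n\mathbf e)\,e^{2\pi in\tau}.
\]
By the duality between cusp forms and the Hecke algebra, this is a cusp form of weight
$2$ on $\Gamma_0(p^2)$, with coefficients in $\Z[\chi]$. Let $\omega_\varphi$ be the
pull-back of $2\pi iF_\varphi\,d\tau$ to $\widetilde X$. It is regular over
$\Z[\chi,1/p]$. We have $T_nF_\varphi=F_{\varphi\circ T_n}$. So the span of the
$\omega_\varphi$ is Hecke stable, lies in $\mathcal V$, and contains a non-zero vector
of every $\Omega_f\subset\mathcal V$.

By Manin's presentation \cite{Man}, $\varphi$ is a function on the oriented edges of
the Farey triangulation of $X_0(p^2)$ which is odd and sums to zero around each
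triangle. In other words, it is a circulation on the dual graph. Circulations are
spanned by simple cycles, so we get the same span by using only those $\varphi$ with
values in $\{0,\pm1\}$ on the edges. Now $T_n\mathbf e$ is a sum of at most
$r\sigma(n)$ symbols $\{\infty,x\}$ multiplied by roots of unity, where $x$ has
denominator at most $rn$. By continued fractions, each symbol is a sum of $O(\log2n)$
edges. For these $\varphi$, therefore,
\begin{equation}\label{coef}
\text{every conjugate of }\varphi(T_n\mathbf e)\text{ is }O(n^2).
\end{equation}

\emph{The choice of $\omega$.} Since each $\Omega_f$ is irreducible, the differentials
\[
\omega=\sum_{g'\in N}g'^*g^*\omega_\varphi\qquad(g\in G)
\]
span $\mathcal V^N$. They are traces from $\widetilde X$, so they are regular on $X$
over $\Z[\chi,1/p]$. By Theorem~\ref{nonvan}, one of them has
$c_0:=c_0(\omega)\neq0$. Note that $c_0\in\Q(\chi)$. The determinant is surjective on
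the diagonal torus, so the pull-back of $\omega$ to $\HH$ is $2\pi iF\,d\tau$ with
\[
F=\frac1p\sum_\gamma F_\varphi(\tau/p)\big|_2\gamma .
\]
The sum is over $\#N\leq2(p+1)$ matrices $\gamma\in\SL_2(\Z)$. They matter only modulo
$p$, so we can take their entries to be $p^{O(1)}$.

\emph{The denominator of $c_0$.} Let $E_2,E_4,E_6$ be the normalized Eisenstein series,
$\Delta$ the discriminant form, and $\partial F=F'/(2\pi i)-E_2F/6$ the Serre
derivative. We have $j'/(2\pi i)=-E_4^2E_6/\Delta$. At $\tau=i$ we have $F=E_6=0$ and
$E_6'/(2\pi i)=-E_4^2/2$. Hence
\begin{equation}\label{c0}
c_0=\lim_{\tau\to i}\frac{-F\Delta}{E_4^2E_6}
=\frac2{1728^2}\cdot\frac{E_4^2\,\partial F}\Delta(i).
\end{equation}
The form $F_\varphi$ is a $\Z[\chi]$-linear combination of forms with coefficients in
$\Z$. By Lemma~\ref{denom}, the modular function $6p^5E_4^2\,\partial F/\Delta$ has
algebraic integer coefficients at every cusp. It is holomorphic on $\HH$, so it is
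integral over $\Z[j]$. Thus $3\cdot1728^2p^5c_0$ is an algebraic integer.

\emph{The size of $c_0$.} By \eqref{c0}, $c_0$ is an absolute constant times $F'(i)$.
The points $\gamma(i)/p$ have imaginary part at least $p^{-O(1)}$, so \eqref{coef} gives
$|c_0|\leq p^{O(1)}$. The map $F_\varphi\mapsto c_0$ is defined over $\Q$, so the same
bound holds for the conjugates of $c_0$.
\end{proof}

\section{Eliminating the curve $E_{(1,-1)}$}\label{last}

Let $\mathcal J$ be the Jacobian of $X$. For $k\in I$, write $\sigma_k$ for the
corresponding automorphism of $K$.

\begin{lemma}\label{kato}
Fix an embedding $\Qb\subset\Qb_q$, and let $\log$ be the logarithm of
$\mathcal J(\Qb_q)$. If $\omega\in\mathcal V^N$ is defined over $\Qb$ and
$Q\in\mathcal J(K)$, then
\[
\sum_{k\in I}\chi(k)\,\langle\omega,\log\sigma_kQ\rangle=0 .
\]
\end{lemma}
\begin{proof}
We may assume $\omega\in\Omega_f^N$. The logarithm is Hecke equivariant. So, as a
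function of $Q$, the sum factors through the $(f,\bar\chi)$-eigenspace of
$\mathcal J(K)\otimes\Qb$. This eigenspace comes from the rational points of a factor of
the Weil restriction $\mathrm{Res}_{K/\Q}\mathcal J$. That factor is isogenous to a
power of the modular abelian variety $A_{f\otimes\chi}$, whose $L$-function is the
product of the $L$-functions of the conjugates of $f\otimes\chi$. Since
$L(f\otimes\chi,1)\neq0$, none of these vanishes at $1$ \cite{Sh}. By Kato's theorem
\cite[Corollary~14.3]{Ka}, a quotient of $J_1(n)$ whose $L$-function does not vanish at
$1$ has finitely many rational points. So the eigenspace is zero.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thmC}$]
Let $p$ be large and suppose that $a+b\neq0$. Put $E=E^{(1,2)}_{(a,b)}$. By hypothesis
$E[p]\cong E'[p]$ for a quadratic twist $E'$ of $E^{(1,2)}_0$. The subalgebra $\Z[i]/p$
of $\End(E'[p])$ is Galois stable, and we transport it to $\cA\subset\End(E[p])$. This
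gives a point
\[
P=(E,\cA)\in X(K).
\]

Let $q$ be one of the primes given by Proposition~\ref{many}. We claim that $P$ and
$P_0$ have the same reduction at \emph{every} prime $\q\mid q$ of $K$. Since
$q\mid a+b$, the curve $E$ has good reduction $\bar E$ at $\q$, with $j(\bar E)=1728$.
Hence $E'[p]$ is unramified at $\q$, and $E'$ has good reduction too. As
$q\equiv1\pmod{4r}$, both reductions are ordinary curves over $\F_q$ with endomorphism
ring $\Z[i]$. On each of them, Frobenius is an element of $\Z[i]$ of prime norm $q<p$,
so it generates the algebra $\Z[i]/p$. The isomorphism $E[p]\cong E'[p]$ respects
Frobenius. Therefore $\cA=\End(\bar E)/p$, which proves the claim.

Fix $\Qb\subset\Qb_q$, with ring of integers $\mathcal O$. All the points $\sigma_kP$ lie
in the residue disc of $P_0$. The number $s$ in \eqref{u} is non-zero and lies in
$q^2\Z_q$. Since $\sigma_kE=E^{(k,2k)}_{(a,b)}$, formulas \eqref{J} and \eqref{u} give
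\[
w_k:=w(\sigma_kP)\equiv-5184\,(\kappa_k-\kappa_{2k})\,s\pmod{s^2\mathcal O}.
\]
Let $\omega$ be given by Proposition~\ref{omega}. All the $c_n(\omega)$ lie in
$\mathcal O$, because $q\nmid6p$. We apply Lemma~\ref{kato} to $Q=[P-P_0]$ and integrate
term by term on the residue disc:
\[
\sum_{k\in I}\chi(k)\sum_{n\geq0}c_n(\omega)\frac{w_k^{n+1}}{n+1}=0 .
\]
The terms with $n\geq1$ lie in $qs\mathcal O$. Dividing by $s$, we obtain
\[
c_0(\omega)\,R\equiv0\pmod{q\mathcal O},\qquad\text{where}\quad
R=(1-\bar\chi(2))\sum_{k\in I}\chi(k)\kappa_k .
\]
The algebraic number $R$ does not depend on $p$. It is non-zero by Lemma~\ref{kappa} and
because $\chi$ is faithful. So, apart from $O(1)$ exceptions, $q$ divides the norm of
$3\cdot1728^2p^5c_0(\omega)$. By Proposition~\ref{omega} this norm is a non-zero integer
with $O(\log p)$ prime factors. But there are at least $p^{0.7}$ primes $q$. This is a
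contradiction once $p$ is large in terms of $r$.
\end{proof}

\end{document}
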